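\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\ensuremath{\mathbb R}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\Ric{\operatorname{Ric}}
\def\Hom{\operatorname{Hom}}
\def\eps{\varepsilon}
\def\norm#1{\left\|#1\right\|}
\def\<{\langle}
\def\>{\rangle}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{Remark}[equation]{Remark}

\begin{document}
\title{A Shi-Tam Inequality\\for Convex Hyperk\"ahler Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a compact hyperk\"ahler four-manifold whose boundary is strictly
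convex and has nonnegative Ricci curvature maximises the total mean curvature
among all mean convex spin fill-ins of nonnegative scalar curvature.
The proof takes place on the boundary and needs only a generalised Killing
spinor there. It combines a path of twisted Dirac operators with a nonlinear
diffusion of the mean curvature.
As an application, we compute the largest total mean curvature of such a
fill-in for every left invariant metric of nonnegative Ricci curvature
on~$S^3$.
\end{abstract}

\maketitle

A lower bound for the scalar curvature of a compact manifold limits
the total mean curvature of its boundary.
Throughout, $\Sigma$ is a closed connected Riemannian spin manifold of
dimension~$n\ge2$ with scalar curvature~$\kappa$.
Mean curvatures are not normalised, so the boundary of the unit ball
has~$H=n$.

\begin{Dfn}
  A {\em fill-in\/} of~$\Sigma$ is a compact connected Riemannian spin
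  manifold~$M$ with~$\partial M=\Sigma$ as Riemannian spin manifolds,
  with scalar curvature~$\kappa_M\ge0$, and with boundary mean
  curvature~$H\ge0$.
  We write~$\Lambda(\Sigma)$ for the supremum of~$\int_\Sigma H$
  over all fill-ins.
\end{Dfn}

This is a spin version of an invariant of Mantoulidis and Miao~\cite{MM}.
Its finiteness is a case of a conjecture of Gromov~\cite{Gromov},
see Shi, Wang and Wei~\cite{SWW}, B\"ar~\cite{Baer},
and Frenck, Hanke and Hirsch~\cite{FHH}.
Its value is known in far fewer cases.
The basic result is the positivity of the Brown-York mass.

\begin{thm}[Shi and Tam, \cite{ST}]\label{STThm}
  If~$\Sigma$ is a strictly convex hypersurface of~$\R^{n+1}$ with mean
  curvature~$H_0$, then every fill-in with~$H>0$ satisfies
  $\int_\Sigma H\le\int_\Sigma H_0$.
\end{thm}

Eichmair, Miao and Wang~\cite{EMW} extended this to star-shaped Euclidean
hypersurfaces with positive mean and scalar curvature.
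For~$n=2$, every metric of positive curvature is covered by
Theorem~\ref{STThm}.
For~$n=3$, isometric embedding into~$\R^4$ is overdetermined,
and already the Berger spheres are out of reach.
It is natural to allow other reference spaces with a parallel spinor.
Their hypersurfaces inherit the following structure, see~\cite{BGM}.
The spinor bundle~$S$ and the Clifford multiplication~$c$ are recalled in
Section~\ref{BoundarySect}.

\begin{Dfn}
  A section~$\psi\ne0$ of~$S\to\Sigma$ is a {\em generalised Killing spinor\/}
  if there is a symmetric endomorphism field~$A$ of~$T\Sigma$ with
  \begin{equation*}
    \nabla_X\psi=-\frac12\,c(AX)\,\psi\;.
  \end{equation*}
  We call~$A$ its {\em shape operator\/} and~$H_0=\tr A$ its
  {\em mean curvature.}
\end{Dfn}

For hypersurfaces in manifolds with a parallel spinor and fill-ins with~$H>0$,
Hijazi and Montiel~\cite{HM} proved that
\begin{equation*}
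  \int_\Sigma H\le\int_\Sigma\frac{H_0^2}H\;.
\end{equation*}
This is weaker than the inequality of Shi and Tam, and it gives no bound
for~$\Lambda(\Sigma)$.
The proof of Theorem~\ref{STThm} does not carry over either.
It uses the whole exterior of~$\Sigma$ in~$\R^{n+1}$ and the positive mass
theorem, whereas a compact Ricci flat domain need not have a complete Ricci
flat extension.
The difficulty of proving Theorem~\ref{STThm} without an exterior
is discussed by Mondal and Yau in~\cite{MY}.

In this paper, we obtain the sharp inequality for~$n=3$ from data on~$\Sigma$
alone.

\begin{thm}\label{MainThm}
  Let~$\dim\Sigma=3$, $\Ric\ge0$ and~$\kappa>0$.
  Assume that~$\Sigma$ carries a generalised Killing spinor~$\psi$
  with shape operator~$A\ge0$ and mean curvature~$H_0$.
  Then every fill-in~$M$ of~$\Sigma$ satisfies
  \begin{equation*}
    \int_\Sigma H\le\int_\Sigma H_0\;.
  \end{equation*}
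  Equality holds if and only if~$\psi$ extends to a parallel spinor on~$M$.
  In this case, $M$ is hyperk\"ahler and~$A$ is the shape operator of its
  boundary.
\end{thm}

We do not assume that~$\psi$ comes from an ambient manifold; for smooth
generalised Killing spinors this can fail even locally, see~\cite{AMM}.
There is also no condition on the ratios of the eigenvalues of~$A$.
When an ambient manifold is given, we get the following statement,
whose second half is an analogue of Cohn-Vossen's rigidity theorem.

\begin{cor}\label{DomainCor}
  Let~$\Omega$ be a compact connected hyperk\"ahler four-manifold whose
  boundary~$\Sigma$ is connected, strictly convex, and has nonnegative Ricci
  curvature. Then~$\Lambda(\Sigma)$ is the total mean curvature
  of~$\partial\Omega$.
  Any other hyperk\"ahler fill-in of~$\Sigma$ with convex boundary
  induces the same shape operator as~$\Omega$.
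\end{cor}

Theorem~\ref{MainThm} and Corollary~\ref{DomainCor} are proved in
Section~\ref{ProofSect}.
In Section~\ref{LeftSect}, we apply them to~$S^3=SU(2)$.
Let~$E_1$, $E_2$, $E_3$ be left invariant vector fields that are orthonormal
for the round metric of radius one, and let~$\sigma_1$, $\sigma_2$, $\sigma_3$
be the dual forms.
Up to isometry, every left invariant metric has the form
\begin{equation*}
  g_x=x_1^2\,\sigma_1^2+x_2^2\,\sigma_2^2+x_3^2\,\sigma_3^2
  \qquad\text{with~$x_1$, $x_2$, $x_3>0$.}
\end{equation*}

\begin{thm}\label{LeftThm}
  If~$g_x$ has nonnegative Ricci curvature, that is,
  if~$x_i^2\le x_j^2+x_k^2$ whenever~$\{i,j,k\}=\{1,2,3\}$, then
  \begin{equation*}
    \Lambda(S^3,g_x)
    =2\pi^2\bigl(2x_1x_2+2x_2x_3+2x_3x_1-x_1^2-x_2^2-x_3^2\bigr)\;.
  \end{equation*}
  The supremum is attained by a hyperk\"ahler ball.
\end{thm}

Behind these results is an upper bound for the first Dirac eigenvalue in a
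conformal class, which holds in all dimensions.
Let~$D$ be the Dirac operator of~$S$.
Given a Hermitian bundle~$E\to\Sigma$ with a smooth family of unitary
connections~$(\nabla^{E,t})_{t\in[0,1]}$, we write~$D_t$ for the twisted Dirac
operators on~$S\otimes E$, and we define the endomorphisms~$K_t$ by
the Weitzenb\"ock formula~$D_t^2=\nabla^*\nabla+K_t$.

\begin{Dfn}
  Let~$k\ge0$ be a smooth function on~$\Sigma$.
  We call~$(E,\nabla^{E,t})$ a {\em positive path of speed at most~$k$\/} if
  \begin{enumerate}
  \item\label{TrivCond} $(E,\nabla^{E,0})$ has a global parallel unitary frame,
  \item\label{PosCond} $K_t\ge(1-t)^2\rho$ for all~$t\in[0,1]$ and some smooth
    function~$\rho>0$ on~$\Sigma$,
  \item\label{SpeedCond} the endomorphism~$\dot D_t=\partial_tD_t$ has
    pointwise operator norm at most~$k$, and
  \item\label{KerCond} $\ker D_1\ne0$.
  \end{enumerate}
\end{Dfn}

\begin{thm}\label{PathThm}
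  Assume that~$\Sigma$ admits a positive path of speed at most~$k$.
  Let~$h\ge0$ be a smooth function such that~$D\varphi=\mu h\varphi$
  has no nonzero solution with~$\mu\in(-1,1)$. Then
  \begin{equation*}
    \int_\Sigma h\le\int_\Sigma k\;,
  \end{equation*}
  and equality implies~$h=k$.
\end{thm}

We prove this in Sections~\ref{FlowSect} and~\ref{PathSect}.
The idea is that moving along the path consumes the weight~$h$ at the
rate~$k$, and that nothing can be left when a kernel appears.
By itself, this only shows that~$h\le k$ somewhere.
To get the integral inequality, we let the weight diffuse into the regions
where it is about to run out.
The Weitzenb\"ock formula shows that this does not lower the eigenvalue,
and the loss of total weight can be made arbitrarily small.

\begin{rem}\label{CreditRem}
  Several ingredients are known.
  The eigenvalue bound for fill-ins in Lemma~\ref{FillLemma}
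  is due to Hijazi and Montiel~\cite{HM}.
  Bounding eigenvalues from above by the distance between two twisting
  connections goes back to Vafa and Witten~\cite{VW}.
  The estimate of the curvature term in Section~\ref{CurvSect} follows
  Llarull~\cite{Llarull} and Goette and Semmelmann~\cite{GS};
  twisting connections with torsion were brought into such estimates by
  Goette~\cite{Goette}.
  For spheres and convex Euclidean hypersurfaces, our family of connections
  is the one used by Li, Su and Wang~\cite{LSW} and by Lockman and
  Zeidler~\cite{LZ}.
  Our diffusion equation is modelled on Bartnik's quasi-spherical
  equation~\cite{Bartnik} as used in~\cite{ST}, but here the metric
  on~$\Sigma$ stays fixed.
\end{rem}

\begin{rem}\label{SpinRem}
  The spin condition on fill-ins cannot be dropped.
  For the Berger sphere~$x=(1,1,a)$ with~$a\le\sqrt2$,
  Theorem~\ref{LeftThm} gives~$\Lambda=2\pi^2a\,(4-a)$.
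  On the other hand, $dr^2+\sigma_1^2+\sigma_2^2+r^2\sigma_3^2$
  for~$0\le r\le a$ is a smooth metric on the disc bundle of the Hopf
  fibration, which is not spin.
  It has scalar curvature~$8-2r^2>0$ and total mean curvature~$2\pi^2$.
  This exceeds~$\Lambda$ if~$a<2-\sqrt3$.
\end{rem}

\begin{rem}\label{ScopeRem}
  We fall short of the most general statement that one might hope for,
  namely Theorem~\ref{STThm} for all convex domains with a parallel spinor.
  The assumption~$\Ric\ge0$ is automatic for convex hypersurfaces of~$\R^4$,
  but not in a curved reference space, and we do not know if it can be removed.
  The assumption~$n=3$ ensures that one generalised Killing spinor trivialises
  a spinor bundle.
  In higher dimensions, our argument applies to flat reference spaces,
  see Remark~\ref{EuclidRem}, but not to general Calabi-Yau,
  $G_2$- or $Spin(7)$-manifolds.
\end{rem}

\section{The Dirac Operator of the Boundary}\label{BoundarySect}

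We fix notation and recall what the existence of a fill-in implies
for the Dirac operator of~$\Sigma$.
We write~$\<\,\cdot\,,\,\cdot\,\>$ for the real part of the Hermitian product,
and~$\Delta=d^*d$ for the nonnegative Laplacian.

Let~$S\to\Sigma$ be the bundle associated to the spin structure of~$\Sigma$
by the complex spinor module in dimension~$n+1$.
It carries the Levi-Civita connection~$\nabla$ of~$\Sigma$
and a Clifford action of~$T\Sigma\oplus\R\nu$,
where~$\nu$ is a parallel unit vector. We put
\begin{equation*}
  c(X)=\nu\cdot X\cdot{}\qquad\text{and}\qquad
  D=\sum_{i=1}^nc(e_i)\nabla_{e_i}\;.
\end{equation*}
Then~$c(X)$ is skewadjoint with~$c(X)^2=-|X|^2$,
and~$\nu$ anticommutes with~$D$ and with all twisted operators~$D_t$.

If~$M$ is a fill-in, then~$S$ is the restriction of the spinor bundle of~$M$,
with~$\nu$ acting as the outward normal.
Let~$B=\nabla^M\nu$ be the shape operator of the boundary.
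We need three standard facts, see~\cite{HM} or~\cite{Baer}.
The Gau\ss\ formula reads
\begin{equation}\label{GaussFormula}
  \nabla^M_X=\nabla_X+\frac12\,c(BX)\qquad\text{for~$X\in T\Sigma$.}
\end{equation}
Every smooth harmonic spinor~$\Phi$ on~$M$ satisfies
\begin{equation}\label{ReillyFormula}
  \int_M\Bigl(|\nabla^M\Phi|^2+\frac{\kappa_M}4\,|\Phi|^2\Bigr)
  =\int_\Sigma\Bigl(\<D\Phi,\Phi\>-\frac H2\,|\Phi|^2\Bigr)\;.
\end{equation}
Finally, write~$\varphi_\pm=\frac12(1\pm i\nu)\varphi$.
For every smooth section~$\varphi$ of~$S$, there is a smooth harmonic
spinor~$\Phi$ on~$M$ with~$\Phi_+=\varphi_+$ along~$\Sigma$,
see~\cite[Section~6]{HM} or~\cite[Proposition~1]{Baer}.

\begin{Lemma}[cf.~\cite{HM}]\label{FillLemma}
  Assume that~$\kappa>0$. Let~$M$ be a fill-in of~$\Sigma$ and put~$h=H/2$.
  \begin{enumerate}
  \item\label{GapItem}
    The equation~$D\varphi=\mu h\varphi$ has no nonzero solution
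    with~$\mu\in(-1,1)$.
  \item\label{EqItem}
    If~$h>0$ and~$D\varphi=h\varphi$,
    then~$\varphi$ extends to a parallel spinor on~$M$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Because~$\kappa>0$, the operator~$D$ is invertible, so we may
  assume~$\mu\ne0$.
  We have~$D\varphi_\pm=\mu h\varphi_\mp$.
  Since~$D$ is selfadjoint, this
  implies~$\int h|\varphi_+|^2=\int h|\varphi_-|^2$.
  Let~$\Phi$ be harmonic with~$\Phi_+=\varphi_+$.
  The right hand side of~\eqref{ReillyFormula} equals
  \begin{equation*}
    \int_\Sigma h\,\bigl(2\mu\<\varphi_-,\Phi_-\>-|\varphi_+|^2-|\Phi_-|^2\bigr)
    =\frac{\mu^2-1}2\int_\Sigma h\,|\varphi|^2
      -\int_\Sigma h\,|\Phi_--\mu\varphi_-|^2\;,
  \end{equation*}
  and the left hand side is nonnegative.
  If~$|\mu|<1$, we get~$h\varphi=0$, hence~$D\varphi=0$ and~$\varphi=0$.
  If~$\mu=1$ and~$h>0$, then~$\Phi$ is parallel and~$\Phi_-=\varphi_-$.
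\end{proof}

The next identity holds for any twisted Dirac operator.

\begin{Lemma}\label{BochnerLemma}
  If~$D_t\varphi=f\varphi$ for a smooth real function~$f$, then
  \begin{equation*}
    \frac12\,\Delta|\varphi|^2
    =f^2|\varphi|^2-\<K_t\varphi,\varphi\>-|\nabla\varphi|^2\;.
  \end{equation*}
\end{Lemma}

\begin{proof}
  We have~$\frac12\Delta|\varphi|^2
  =\<\nabla^*\nabla\varphi,\varphi\>-|\nabla\varphi|^2$
  and~$D_t^2\varphi=f^2\varphi+c(\operatorname{grad}f)\varphi$.
  The last term is orthogonal to~$\varphi$.
\end{proof}

A generalised Killing spinor has constant length and satisfies
\begin{equation}\label{KillingFormula}
  D\psi=\frac{H_0}2\,\psi\qquad\text{and}\qquad\kappa=H_0^2-|A|^2\;.
\end{equation}
The first equation holds because~$A$ is symmetric.
The second follows from Lemma~\ref{BochnerLemma} for the untwisted operator,
where~$K=\kappa/4$.

\section{Diffusion of the Weight}\label{FlowSect}

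In this section, we fix a positive path of speed at most~$k$, a number~$\eps>0$,
and a smooth function~$u_0>0$ on~$\Sigma$.
We consider the initial value problem
\begin{equation}\label{FlowEq}
  \partial_tu=\frac12\,\Delta w+(1-t)^2\rho\,w-\eps-k\;,\qquad
  w=\frac\eps{u^2}\;,\qquad u|_{t=0}=u_0\;.
\end{equation}
Its leading part is~$\partial_tu=-\eps u^{-3}\Delta u$,
so it is parabolic as long as~$u>0$.

\begin{Lemma}\label{ExistLemma}
  Equation~\eqref{FlowEq} has a smooth solution on~$\Sigma\times[0,1)$,
  and there is~$\delta>0$ such that~$u\ge\delta\,(1-t)$.
\end{Lemma}

\begin{proof}
  Choose~$0<\delta<\min u_0$ so small that
  \begin{equation*}
    \frac\eps{\delta^2}\,\min\rho>\eps+\max k\;.
  \end{equation*}
  A smooth solution exists for a short time.
  Suppose that~$u-\delta(1-t)$ vanishes for the first time at~$(p,t)$
  with~$t<1$. Then~$\partial_tu\le-\delta$ there.
  But~$w(\,\cdot\,,t)$ is maximal at~$p$, so~$\Delta w\ge0$ at~$(p,t)$,
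  and~\eqref{FlowEq} gives
  \begin{equation*}
    \partial_tu\ge\frac{\eps\rho}{\delta^2}-\eps-k>0\;.
  \end{equation*}
  This contradiction proves the lower bound.

  At a spatial maximum of~$u$, we have~$\Delta w\le0$ and
  hence~$\partial_tu\le\eps\delta^{-2}\max\rho$.
  So~$u$ is also bounded from above.
  Thus~\eqref{FlowEq} is a uniformly parabolic equation in divergence form
  with bounded solution on each~$\Sigma\times[0,T]$ with~$T<1$.
  By the interior H\"older and Schauder estimates~\cite[Chapter~V]{LSU},
  the solution extends smoothly to all~$t<1$.
\end{proof}

For~$t<1$, the operator~$D_t$ is invertible by~\eqref{PosCond}.
Let~$\mu(t)>0$ be the smallest absolute value of an eigenvalue
of~$u_t^{-1/2}D_t\,u_t^{-1/2}$. Then
\begin{equation}\label{RayleighFormula}
  \mu(t)^2=\bigl\|u_t^{1/2}D_t^{-1}u_t^{1/2}\bigr\|^{-2}
  =\min_{\varphi\ne0}\;
  \frac{\int_\Sigma u_t^{-1}|D_t\varphi|^2}{\int_\Sigma u_t\,|\varphi|^2}\;.
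\end{equation}

\begin{Proposition}\label{MonoProp}
  If~$\mu(0)\ge1$, then~$\mu(t)\ge1$ for all~$t\in[0,1)$.
\end{Proposition}

\begin{proof}
  The bounded operators~$u_t^{1/2}D_t^{-1}u_t^{1/2}$ depend smoothly on~$t$,
  so~$\mu$ is locally Lipschitz.
  Fix~$t\in(0,1)$ where~$\mu$ is differentiable.
  As~$\nu$ anticommutes with~$D_t$, the spectrum is symmetric,
  and we can choose~$\varphi$ with
  \begin{equation*}
    D_t\varphi=\mu\,u\,\varphi\qquad\text{and}\qquad
    \int_\Sigma u\,|\varphi|^2=1\;.
  \end{equation*}
  For this fixed~$\varphi$, the quotient in~\eqref{RayleighFormula}
  is at least~$\mu^2$ at all times, with equality at time~$t$.
  So both have the same derivative at~$t$, which gives
  \begin{equation}\label{DerivFormula}
    \dot\mu=\int_\Sigma\<\dot D_t\varphi,\varphi\>
      -\mu\int_\Sigma\dot u\,|\varphi|^2
    \ge-\int_\Sigma(k+\mu\dot u)\,|\varphi|^2\;.
  \end{equation}

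  By Lemma~\ref{BochnerLemma} and~\eqref{PosCond},
  \begin{equation*}
    \frac12\,\Delta|\varphi|^2+(1-t)^2\rho\,|\varphi|^2
    \le\mu^2u^2\,|\varphi|^2\;.
  \end{equation*}
  We multiply by~$w$ and integrate by parts. Because~$u^2w=\eps$,
  equation~\eqref{FlowEq} yields
  \begin{equation*}
    \int_\Sigma\dot u\,|\varphi|^2
    \le\int_\Sigma\bigl((\mu^2-1)\,\eps-k\bigr)\,|\varphi|^2\;.
  \end{equation*}
  Inserting this into~\eqref{DerivFormula}, we find
  \begin{equation*}
    \dot\mu\ge(\mu-1)\int_\Sigma\bigl(k-\eps\mu(\mu+1)\bigr)\,|\varphi|^2\;.
  \end{equation*}
  On~$[0,T]$ with~$T<1$, we
  have~$\int k|\varphi|^2\le C:=\max k/(\delta(1-T))$.
  Hence~$\dot\mu\ge-C(1-\mu)$ at almost all times at which~$\mu<1$.
  Gronwall's inequality applied to~$\max(1-\mu,0)$ proves the claim.
\end{proof}

\section{The Eigenvalue Estimate}\label{PathSect}

We now let the weight run out and then let~$\eps$ tend to zero.

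\begin{proof}[Proof of Theorem~\ref{PathThm}]
  By~\eqref{TrivCond}, the operator~$D_0$ is a sum of copies of~$D$,
  so~$D$ is invertible.
  For a function~$f\ge0$, consider the compact selfadjoint
  operator~$G(f)=f^{1/2}D^{-1}f^{1/2}$.
  If~$G(h)\eta=\lambda\eta$ with~$\lambda\ne0$ and~$\eta\ne0$,
  then~$\varphi=D^{-1}h^{1/2}\eta$ is a nonzero solution
  of~$D\varphi=\lambda^{-1}h\varphi$, and it is smooth by elliptic regularity.
  Our assumption therefore gives~$\norm{G(h)}\le1$.
  The smooth positive functions
  \begin{equation*}
    h_\eps=\frac{h+\eps}{\max\bigl(1,\norm{G(h+\eps)}\bigr)}
  \end{equation*}
  satisfy~$\norm{G(h_\eps)}\le1$ and converge uniformly to~$h$
  as~$\eps\to0$.

  Fix~$\eps>0$ and solve~\eqref{FlowEq} with~$u_0=h_\eps$.
  Then~$\mu(t)\ge1$ for all~$t<1$ by Proposition~\ref{MonoProp}.
  Let~$0\ne\Psi\in\ker D_1$.
  Since~$K_1\ge0$, the section~$\Psi$ is parallel,
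  and we may assume that~$|\Psi|=1$.
  By~\eqref{SpeedCond}, we have~$|D_t\Psi|\le(1-t)\,k$.
  Hence~\eqref{RayleighFormula} and Lemma~\ref{ExistLemma} imply
  \begin{equation*}
    \int_\Sigma u_t
    \le\int_\Sigma\frac{|D_t\Psi|^2}{u_t}
    \le\frac{1-t}\delta\int_\Sigma k^2\longrightarrow0
    \qquad\text{as~$t\to1$.}
  \end{equation*}
  Integrating~\eqref{FlowEq} over~$\Sigma\times[0,1)$, we conclude that
  \begin{equation}\label{BalanceFormula}
    \int_\Sigma h_\eps+\int_0^1\!\!\int_\Sigma(1-t)^2\rho\,w
    =\int_\Sigma k+\eps\vol(\Sigma)\;.
  \end{equation}
  The second term is positive and~$\delta$ has disappeared,
  so the limit~$\eps\to0$ gives~$\int h\le\int k$.

  Assume that equality holds, and fix~$T<1$.
  By~\eqref{BalanceFormula}, the integral of~$w$ over~$\Sigma\times[0,T]$
  tends to zero with~$\eps$.
  For every smooth function~$f\ge0$, equation~\eqref{FlowEq} gives
  \begin{equation*}
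    0\le\int_\Sigma f\,u_T
    =\int_\Sigma f\,(h_\eps-T\eps-Tk)
      +\int_0^T\!\!\int_\Sigma w\,\Bigl(\frac12\,\Delta f+(1-t)^2\rho f\Bigr)\;.
  \end{equation*}
  The right hand side converges to~$\int f\,(h-Tk)$.
  Thus~$h\ge Tk$ for all~$T<1$.
  As the integrals of~$h$ and~$k$ agree, we have~$h=k$.
\end{proof}

\section{A Path of Connections with Torsion}\label{CurvSect}

Let~$\Sigma$, $\psi$ and~$A$ be as in Theorem~\ref{MainThm}.
We construct a positive path of speed at most~$H_0/2$.

The eigenbundles of~$c(e_1)c(e_2)c(e_3)$ split~$S$ into two parallel Clifford
subbundles of rank two.
Let~$S_0$ be one of them in which~$\psi$ has a nonzero component.
For~$s\in[0,1]$, consider the connection
\begin{equation}\label{ConnFormula}
  \nabla^s_X=\nabla_X+\frac s2\,c(AX)
\end{equation}
on~$S_0$.
It is the spin lift of the metric connection~$\nabla_XY\pm s\,AX\times Y$
on~$T\Sigma$, where the sign depends on~$S_0$.
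In particular, its holonomy lies in~$SU(2)$.
The component of~$\psi$ in~$S_0$ is $\nabla^1$-parallel,
so~$(S_0,\nabla^1)$ has a global parallel unitary frame.

Let~$R\in\operatorname{End}(\Lambda^2T\Sigma)$ be the curvature operator,
normalised by~$\tr R=\kappa/2$.
For orthonormal~$X$, $Y$, we put~$c(X\wedge Y)=c(X)c(Y)$.

\begin{Lemma}\label{CurvLemma}
  The curvature of~$\nabla^s$ on~$\beta\in\Lambda^2T\Sigma$
  is~$-\frac12\,c(P_s\beta)$, where
  \begin{equation*}
    P_s=(1-s)\,R+s(1-s)\,\Lambda^2A\;.
  \end{equation*}
  The endomorphism~$P_s$ is symmetric and satisfies
  \begin{equation*}
    \tr P_s=(1-s^2)\,\frac\kappa2\qquad\text{and}\qquad P_s\le\tr P_s\;.
  \end{equation*}
\end{Lemma}

\begin{proof}
  The curvature of~\eqref{ConnFormula} is
  \begin{equation*}
    -\frac12\,c(R\beta)+\frac s2\,c\bigl((d^\nabla\!A)(\beta)\bigr)
    +\frac{s^2}2\,c\bigl((\Lambda^2A)\beta\bigr)\;.
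  \end{equation*}
  It vanishes for~$s=1$.
  Using this to eliminate~$d^\nabla\!A$ gives the formula for~$P_s$.
  By~\eqref{KillingFormula}, we have~$\tr\Lambda^2A=\kappa/2=\tr R$,
  which gives the trace.
  In dimension three, the Hodge star identifies~$\tr R-R$ with~$\Ric$,
  so~$R\le\tr R$.
  Since~$A\ge0$, we also have~$0\le\Lambda^2A\le\tr\Lambda^2A$.
\end{proof}

We take~$E=S_0^*$, with~$\nabla^{E,t}$ dual to~$\nabla^s$ for~$s=1-t$.
Then~$S\otimes E=\Hom(S_0,S)$.

\begin{Proposition}\label{PathProp}
  The family~$(E,\nabla^{E,t})$ is a positive path of speed at most~$H_0/2$,
  with~$\rho=\kappa/4$.
\end{Proposition}

\begin{proof}
  We have already seen~\eqref{TrivCond}.
  At~$t=1$, the inclusion~$S_0\to S$ is parallel, which gives~\eqref{KerCond}.
  Let~$e_1$, $e_2$, $e_3$ be an orthonormal eigenbasis of~$A$ with
  eigenvalues~$a_i\ge0$. For~$\Phi\in\Hom(S_0,S)$, we have
  \begin{equation*}
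    \dot D_t\Phi=\frac12\sum_{i=1}^3a_i\,c(e_i)\circ\Phi\circ c(e_i)\;.
  \end{equation*}
  Each map~$\Phi\mapsto c(e_i)\Phi\,c(e_i)$ is an isometry,
  so~$|\dot D_t|\le H_0/2$. This is~\eqref{SpeedCond}.

  For~\eqref{PosCond}, we diagonalise~$P_s$ instead.
  In dimension three, we can choose a new orthonormal basis such that
  \begin{equation*}
    \beta_1=e_2\wedge e_3\;,\qquad\beta_2=e_3\wedge e_1\;,\qquad
    \beta_3=e_1\wedge e_2
  \end{equation*}
  are eigenvectors of~$P_s$, with eigenvalues~$p_1$, $p_2$, $p_3$.
  By Lemma~\ref{CurvLemma}, the curvature of~$\nabla^{E,t}$ on~$\beta_i$ acts
  as~$\Phi\mapsto\frac12\,p_i\,\Phi\circ c(\beta_i)$.
  So the Weitzenb\"ock endomorphism is
  \begin{equation}\label{KFormula}
    K_t=\frac\kappa4-\frac12\sum_{i=1}^3p_iJ_i\;,\qquad\text{where}\qquad
    J_i\Phi=-c(\beta_i)\circ\Phi\circ c(\beta_i)\;.
  \end{equation}
  The~$c(\beta_i)$ multiply like the quaternion units.
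  Hence the~$J_i$ are commuting selfadjoint involutions with~$J_1J_2J_3=1$.
  On a common eigenspace, either all of them equal~$1$, or exactly one does.
  The eigenvalues of~$\sum p_iJ_i$ are therefore among~$\tr P_s$
  and the numbers~$2p_i-\tr P_s$.
  By Lemma~\ref{CurvLemma}, none of these exceeds~$\tr P_s$. Thus
  \begin{equation*}
    K_t\ge\frac\kappa4-(1-s^2)\,\frac\kappa4=(1-t)^2\,\frac\kappa4\;.\qedhere
  \end{equation*}
\end{proof}

\begin{Remark}\label{EuclidRem}
  Let~$\Sigma\subset\R^{n+1}$ be a convex hypersurface with~$\kappa>0$
  and shape operator~$A$, for any~$n\ge2$.
  Then~\eqref{ConnFormula} with~$s=1$ trivialises all of~$S$,
  and~$P_s=(1-s^2)\,\Lambda^2A$ by the Gau\ss\ equation.
  Formula~\eqref{KFormula} holds with a sum over the two-forms~$e_i\wedge e_j$
  built from an eigenbasis of~$A$, and all coefficients are nonnegative.
  So~$E=S^*$ again gives a positive path of speed at most~$H_0/2$.
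  Together with Lemma~\ref{FillLemma} and Theorem~\ref{PathThm},
  this recovers Theorem~\ref{STThm} without the positive mass theorem.
\end{Remark}

\section{Proof of the Mean Curvature Estimate}\label{ProofSect}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{MainThm}]
  Let~$M$ be a fill-in.
  By Lemma~\ref{FillLemma}~\eqref{GapItem} and Proposition~\ref{PathProp},
  we can apply Theorem~\ref{PathThm} with~$h=H/2$ and~$k=H_0/2$.
  This gives~$\int H\le\int H_0$.

  If equality holds, then~$H=H_0$.
  This function is positive by~\eqref{KillingFormula},
  because~$\kappa>0$ and~$A\ge0$.
  Moreover~$D\psi=h\psi$, so~$\psi$ extends to a parallel spinor on~$M$
  by Lemma~\ref{FillLemma}~\eqref{EqItem}.

  Conversely, assume that~$\psi$ extends to a parallel spinor.
  Then~\eqref{GaussFormula} gives~$c(BX)\psi=c(AX)\psi$ for all~$X$.
  Hence~$B=A$, and equality holds.
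  Finally, a four-manifold with a nonzero parallel spinor has holonomy
  in~$SU(2)$, so it is hyperk\"ahler.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{DomainCor}]
  A hyperk\"ahler manifold is Ricci flat and has a parallel spinor for its
  natural spin structure, which is the one we use.
  By~\eqref{GaussFormula}, this spinor restricts to a generalised Killing spinor
  on~$\Sigma$ whose shape operator is that of~$\partial\Omega$.
  By~\eqref{KillingFormula} and strict convexity, we have~$\kappa>0$.
  So Theorem~\ref{MainThm} applies, and~$\Omega$ is a fill-in that realises
  equality.

  If~$\Omega'$ is a second hyperk\"ahler fill-in with convex boundary,
  we may also exchange the roles of~$\Omega$ and~$\Omega'$.
  Hence the total mean curvatures agree, and so do the shape operators
  by the equality case of Theorem~\ref{MainThm}.
\end{proof}

\section{Left Invariant Metrics on the Three-Sphere}\label{LeftSect}

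We check the assumptions of Theorem~\ref{MainThm} for the metrics~$g_x$,
and we construct the optimal fill-in.
In this section, $(i,j,k)$ is a cyclic permutation of~$(1,2,3)$,
and~$[E_j,E_k]=2E_i$.
Put~$v=x_1x_2x_3$, so that~$\vol(g_x)=2\pi^2v$.
The orthonormal frame~$e_i=E_i/x_i$ satisfies
\begin{equation*}
  [e_j,e_k]=2\lambda_i\,e_i\qquad\text{with}\qquad\lambda_i=\frac{x_i^2}v\;.
\end{equation*}
Consider the left invariant connection for which the derivative of~$e_l$ in the
direction~$e_i$ is~$b_i\,e_i\times e_l$, with constants~$b_i$.
Its curvature on~$e_j\wedge e_k$
is~$(b_jb_k-2\lambda_ib_i)\,e_i\times{}$.
So the choice~$b_i=2/x_i$ gives a flat connection.
The Levi-Civita connection corresponds to
\begin{equation*}
  b_i=m_i:=\frac{x_j^2+x_k^2-x_i^2}v\;,
\end{equation*}
and the Ricci tensor has eigenvalues~$2m_jm_k$, see~\cite{Milnor}.
Since~$m_j+m_k>0$, we have~$\Ric\ge0$ if and only if all~$m_i\ge0$,
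and then~$\kappa>0$.

\begin{Lemma}\label{LeftLemma}
  The metric~$g_x$ carries a generalised Killing spinor with~$Ae_i=a_ie_i$,
  where
  \begin{equation*}
    a_i=\frac{x_i^2-(x_j-x_k)^2}v\;.
  \end{equation*}
  If~$\Ric\ge0$, then~$A>0$.
\end{Lemma}

\begin{proof}
  We have~$a_i=2/x_i-m_i$.
  Let~$S_0\subset S$ be the summand on which~$c(e_j)c(e_k)=c(e_i)$.
  On~$S_0$, the endomorphism~$e_i\times{}$ lifts to~$\frac12c(e_i)$,
  so the flat connection above lifts to~$\nabla_X+\frac12c(AX)$.
  As~$S^3$ is simply connected, it has a nonzero parallel section.
  If~$\Ric\ge0$, then~$x_i^2\le x_j^2+x_k^2<(x_j+x_k)^2$ for all~$i$.
  So the~$x_i$ satisfy the strict triangle inequalities, and all~$a_i>0$.
\end{proof}

The hyperk\"ahler metrics in the next lemma are classical,
see Gibbons and Pope~\cite{GP} and Atiyah and Hitchin~\cite{AH}.
We verify that they close up smoothly.

\begin{Lemma}\label{BallLemma}
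  For every~$x$, there is a Ricci flat spin four-manifold, homeomorphic to a
  ball, whose boundary is~$(S^3,g_x)$ with shape operator~$A$.
\end{Lemma}

\begin{proof}
  Starting from~$x$, we solve the system
  \begin{equation}\label{ODEFormula}
    \frac{dx_i}{dr}=a_i\,x_i=\frac{x_i^2-(x_j-x_k)^2}{x_jx_k}
  \end{equation}
  in the direction of decreasing~$r$.
  The slices of the metric~$dr^2+g_{x(r)}$ have shape operator~$A$.
  The frame~$e_1$, $e_2$, $e_3$, $\partial_r$ is parallel along~$\partial_r$.
  By~\eqref{GaussFormula} and the proof of Lemma~\ref{LeftLemma},
  the spin connection on~$S_0$ has the connection
  form~$\sum\sigma_i\,c(e_i)$ in this frame.
  This form is flat and independent of~$r$.
  Hence there is a parallel spinor, and the metric is Ricci flat.

  Put~$w_i=x_jx_k$ and introduce the parameter~$\tau\ge0$
  by~$d\tau=-dr/v$.
  Then~\eqref{ODEFormula} becomes the Darboux-Halphen system
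  \begin{equation*}
    \dot w_i=-2\,(w_iw_j+w_iw_k-w_jw_k)\;.
  \end{equation*}
  Since~$(w_i-w_k)\dot{\ }=-4w_j\,(w_i-w_k)$, the order of the~$w_i$ is
  preserved, say~$w_1\le w_2\le w_3$.
  The quantities~$q=(w_3-w_1)/w_1$ and~$W=w_1+w_2+w_3$ satisfy
  \begin{equation*}
    \dot q=-2\Bigl(w_2+w_3\,\frac{w_2-w_1}{w_1}\Bigr)\,q\le-2w_2\,q
    \qquad\text{and}\qquad
    \dot W=-2\,(w_1w_2+w_2w_3+w_3w_1)\;.
  \end{equation*}
  So~$q$ is nonincreasing, the~$w_i$ stay comparable to each other,
  and~$-\dot W$ is comparable to~$W^2$.
  The solution therefore exists for all~$\tau\ge0$,
  with all~$w_i$ comparable to~$1/(1+\tau)$. It follows that~$q\to0$.

  Now~$(1/W)\dot{\ }=\frac23+O(q^2)$.
  This gives~$2\tau w_2\to1$, and hence~$q=O(\tau^{-2/3})$.
  Using the same two equations once more, we get~$1/W=\frac23\tau+O(1)$
  and then~$q=O(\tau^{-1})$.
  Consequently
  \begin{equation*}
    w_i=\frac1{2\tau}+O(\tau^{-2})\qquad\text{and}\qquad
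    x_i^2=\frac{w_jw_k}{w_i}=\frac1{2\tau}+O(\tau^{-2})\;.
  \end{equation*}
  Thus~$\tau=\infty$ lies at finite distance, and we normalise~$r$ to vanish
  there. Then~$x_i=r+O(r^3)$.
  The right hand side of~\eqref{ODEFormula} is a smooth function of the
  ratios~$x_l/x_{l'}$.
  It follows that~$x_i'=1+O(r^2)$, that these ratios have derivative~$O(r)$,
  and that~$x_i''=O(r)$.

  Regarding~$r$ as the radius on~$\R^4$, we see that the metric extends over the
  origin with regularity~$C^{1,1}$.
  In harmonic coordinates, its coefficients are of class~$W^{2,p}$ for
  all~$p<\infty$ and solve the elliptic system~$\Ric=0$ almost everywhere.
  So they are smooth, compare~\cite{DK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LeftThm}]
  By Lemma~\ref{LeftLemma} and Theorem~\ref{MainThm}, we have
  \begin{equation*}
    \Lambda(S^3,g_x)\le2\pi^2v\,(a_1+a_2+a_3)
    =2\pi^2\bigl(2x_1x_2+2x_2x_3+2x_3x_1-x_1^2-x_2^2-x_3^2\bigr)\;.
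  \end{equation*}
  The ball of Lemma~\ref{BallLemma} is a fill-in that attains this value.
  It is hyperk\"ahler by the equality case of Theorem~\ref{MainThm}.
\end{proof}

\end{document}
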